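\documentclass{amsproc}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}

\title[A Nash type realization of three-dimensional manifolds]
{A Nash type realization of orientable three-dimensional manifolds by smooth
complete rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed connected orientable $3$-manifold is diffeomorphic to
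the real locus of a smooth complete real algebraic variety birational to $\PP^3$.
Koll\'ar showed that this fails for projective varieties, and that it holds if
varieties are replaced by Moishezon manifolds. We encode a $3$-manifold by a
labelled link and decompose the link by band moves into basic knots. Each basic
knot is a fibre of a conic bundle, which allows us to realize all the surgeries by
flops without leaving the category of schemes.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

By a {\it real variety} we mean a geometrically integral separated scheme of finite
type over $\R$. It is {\it complete} if it is proper over $\R$, and {\it rational}
if it is birational to a projective space over $\R$. In 1952, Nash \cite{Na}
conjectured that every closed connected manifold is diffeomorphic to the real locus
$X(\R)$ of a smooth projective rational variety $X$.

In dimension two, the conjecture is contradicted by an older result \cite{Co}.

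\begin{theorem}[Comessatti]
If the real locus of a smooth projective rational surface is orientable, then it is
a sphere or a torus.
\end{theorem}

Smooth complete surfaces are projective, so nothing is gained in this dimension by
weakening projectivity. In dimension three, Koll\'ar proved two theorems which point
in opposite directions (see \cite{Ko98} and \cite[Theorems 1.2 and 1.3]{Ko02}, and
\cite{Ma} for a survey).

\begin{theorem}[Koll\'ar]
\label{proj}
Let $X$ be a smooth projective rational threefold with $X(\R)$ orientable. Up to
connected sums with copies of $\R P^3$ and $S^1\times S^2$, the manifold $X(\R)$ is
Seifert fibred, a connected sum of lens spaces, a torus bundle over $S^1$, doubly
covered by such a bundle, or one of finitely many possible exceptions.
\end{theorem}

\begin{theorem}[Koll\'ar]
\label{moish}
Every closed connected $3$-manifold is diffeomorphic to the real locus of a real
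Moishezon manifold obtained from $\PP^3$ by smooth blow-ups and blow-downs.
\end{theorem}

A Moishezon manifold is an algebraic space. It need not be an algebraic variety,
since some of its points may have no affine neighbourhood. The proof of Theorem
\ref{moish} flops rational curves which approximate arbitrary knots, and it does not
provide affine neighbourhoods along the new curves. Complete varieties lie between
the two theorems, and two questions arise:
(1) do the restrictions of Theorem \ref{proj} hold for complete varieties;
(2) if they do not, which orientable manifolds occur?
Special examples of non-projective real loci are known. Torus bundles are
constructed in \cite[Section 6]{Ko02}. Also, by \cite{Su} the icosahedron underlies
a non-singular complete fan, and the real locus of its toric variety is hyperbolic.
To our knowledge, however, the second question has remained open. Our main theorem
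answers both.

\begin{theorem}
\label{main1}
Every closed connected orientable $3$-manifold is diffeomorphic to the real locus of
a smooth complete rational real variety.
\end{theorem}

Thus, for orientable $3$-manifolds, the Nash conjecture becomes true when
``projective'' is replaced by ``complete''. We do not settle the non-orientable
case (see Remark \ref{nonor}).

The plan of the proof resembles that of Kuroki's classification of $6$-dimensional torus
manifolds \cite{Ku}. He encodes a manifold by a labelled graph and cuts the graph
until only a few basic graphs remain, each having an explicit model. A cut through
two edges is not a connected sum, and his key step makes it possible by inserting an
auxiliary standard piece with suitable labels. We work with labelled
links. Our cuts go through two strands of a knot, and the auxiliary piece is a pair
of parallel curves with opposite labels. The knots which remain are fibres of conic
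bundles. They can be flopped inside Zariski open sets, and this is why the result is
a variety.

\begin{remark}
Several ideas are borrowed. The reduction to surgeries which are trivial
mod $2$ is due to Benedetti--Marin \cite{BM}. Realizing them by flops, after blowing
up curves without real points, is due to Koll\'ar \cite{Ko02}. Gluing locally
projective modifications goes back to Hironaka \cite[Appendix B]{Ha}. The move in
Section \ref{sect5} is an annulus twist (see \cite{Li}, \cite{Os}). The twisting
maps in Section \ref{sect6} are analogues of those used for surfaces in \cite{HM}
and \cite{KoMa}.
\end{remark}

The paper is organized as follows. Section \ref{sect2} recalls surgeries and flops.
Section \ref{sect3} introduces families of circles and proves the key algebraic
fact, Proposition \ref{key}. Section \ref{sect4} constructs the basic knots, and
Section \ref{sect5} describes the cutting operation. Section \ref{sect6} shows that
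a basic knot can be moved algebraically throughout its isotopy class. In Section
\ref{sect7} we decompose an arbitrary labelled link into basic knots and prove
Theorem \ref{main1}.

\section{Real loci and surgeries}
\label{sect2}

Varieties and maps are defined over $\R$ unless we say otherwise. Knots, links and
isotopies are smooth.

\subsection{Birational diffeomorphisms}

A birational map between smooth projective varieties is a {\it birational
diffeomorphism} if it restricts to an isomorphism between Zariski open sets which
contain all the real points. Blowing up a closed subscheme without real points, and
then resolving the singularities, gives such a map. We always use resolutions which
are isomorphisms over the smooth locus.

Let $\Phi:Z\dashrightarrow Y$ be a birational map with $Z$ smooth and $Y$
projective. The {\it centre} on $Y$ of a prime divisor $D\subset Z$ is the Zariski
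closure of the image of its generic point.

\subsection{Labelled links}

Let $K$ be a knot in a closed oriented $3$-manifold $N$, with meridian $\mu$.
A {\it label} on $K$ is a slope whose intersection number with $\mu$ is $\pm2$.
If $\lambda$ is the longitude of a framing, the labels are the slopes $n\mu+2\lambda$
with $n$ odd. A {\it labelled link} is a link $L$ with a label on each component.
We write $N(L)$ for the result of Dehn surgery along the labels.

\begin{theorem}[Benedetti--Marin]
\label{BM}
Let $M$ and $N$ be closed connected orientable $3$-manifolds with
$\dim H_1(M;\Z/2)=\dim H_1(N;\Z/2)$. Then $M$ is diffeomorphic to $N(L)$ for some
labelled link $L\subset N$.
\end{theorem}

Indeed, by \cite{BM} (see \cite[Theorem 2.5]{Ko02}), $M$ is obtained from $N$ by a
sequence of surgeries which are trivial mod $2$. Each of these is a composite of
surgeries along labelled knots \cite[Proposition 3.9]{Ko02}. Moving each knot off
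the solid tori attached earlier gives a link in $N$.

\subsection{Flops}
\label{sect2.3}

Let $C\cong\PP^1_{\R}$ be a curve with normal bundle $\OO(-1)^{\oplus2}$ in a smooth
threefold $X$. Its blow-up has exceptional divisor $\PP^1\times\PP^1$. Contracting
the other ruling gives the {\it flop} $X^+$, which is in general only a smooth
algebraic space. A real subbundle $\OO(-1)$ of the normal bundle defines a M\"obius
band with core $C(\R)$. The boundary of this band is a label, and $X^+(\R)$ is the
result of surgery on $X(\R)$ along this label \cite[Proposition 3.8]{Ko02}.

\section{Labelled links induced from families of circles}
\label{sect3}

In this section, $Y$ is a smooth projective threefold with $Y(\R)$ oriented.

\begin{definition}
A {\it family of circles} on $Y$ consists of a smooth surface $V$, a smooth
projective morphism $\pi:\CC\to V$ with geometric fibres $\PP^1$, and a birational
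map $\Phi:\CC\dashrightarrow Y$, satisfying the following condition:
\begin{itemize}
\item[$(*)$] for every prime divisor $D\subset\CC$ which dominates $V$, the centre
of $D$ on $Y$ is a divisor or has no real points.
\end{itemize}
Suppose that the fibre over $v\in V(\R)$ has real points, and that $\Phi$ is a local
isomorphism at all of them. Then the knot $\Phi(\pi^{-1}(v)(\R))$ is called a
{\it member} of the family. The nearby members give it a {\it natural framing}.
\end{definition}

\begin{lemma}
\label{invariance}
If $\Phi$ is a family of circles on $Y$ and $\sigma:Y\dashrightarrow Y'$ is a
birational diffeomorphism, then $\sigma\circ\Phi$ is a family of circles on $Y'$.
\end{lemma}

\begin{proof}
Suppose that the centre $Z'$ of $D$ on $Y'$ has a real point. Then $\sigma^{-1}$ is
a local isomorphism at that point, and hence at the generic point of $Z'$. So the
centre of $D$ on $Y$ has a real point and has the same dimension as $Z'$. If $D$
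dominates $V$, both centres are divisors by $(*)$.
\end{proof}

\begin{lemma}
\label{resolve}
Let $(\pi_j:\CC_j\to V_j,\ \Phi_j)$, $1\le j\le r$, be families of circles on $Y$.
There is a birational morphism $\widetilde Y\to Y$ from a smooth projective variety
which is a birational diffeomorphism and has the following property: after each
$V_j$ is replaced by a dense open subset, each $\Phi_j$ is an open immersion
$\CC_j\to\widetilde Y$.
\end{lemma}

\begin{proof}
Each $\Phi_j$ contracts finitely many prime divisors. Those which dominate $V_j$
have centres without real points. By Zariski's lemma \cite[Lemma 2.45]{KM}, finitely
many blow-ups of their successive centres make all these centres divisors. Let
$\widetilde Y$ be a resolution of the resulting variety. All the modifications take
place over a closed subset of $Y$ without real points.

Now $\Phi_j:\CC_j\dashrightarrow\widetilde Y$ contracts no divisor dominating $V_j$.
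Its indeterminacy locus has dimension at most one, so it does not dominate $V_j$
either. After shrinking $V_j$, the map $\Phi_j$ is a birational morphism which
contracts no divisor. Its target is smooth, so it is an open immersion
\cite[Corollary 2.63]{KM}.
\end{proof}

The families in the next statement need not be related to one another.

\begin{proposition}
\label{key}
Let $L=K_1\cup\dots\cup K_r$ be a link in $Y(\R)$ such that each $K_j$ is a member
of some family of circles, with natural framing $\lambda_j$. Give $K_j$ the label
$\epsilon_j\mu_j+2\lambda_j$, where $\epsilon_j=\pm1$ is arbitrary. Then there is a
smooth complete variety $X$, birational to $Y$, such that $X(\R)$ is diffeomorphic
to $Y(\R)(L)$.
\end{proposition}

\begin{proof}
{\it Step 1: general fibres.}
Apply Lemma \ref{resolve} and regard $\CC_j$ as an open subset of $\widetilde Y$.
Choose points $v_j\in V_j(\R)$ one after another, close to the points which define
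the $K_j$, and put $C_j=\pi_j^{-1}(v_j)\cong\PP^1_\R$. For $i<j$ the set
$\pi_j(C_i\cap\CC_j)$ has dimension at most one. So we can choose the $v_j$ such
that the complex curves $C_j$ are pairwise disjoint. The framed link
$\bigcup C_j(\R)$ is isotopic to $L$ with its natural framings.

{\it Step 2: curves without real points.}
Choose a non-real point $a_j\in C_j(\C)$, and a vector
$d_j\in T_{v_j}V_j\otimes\C$ whose real and imaginary parts are independent. Let
$\zeta\subset\widetilde Y_\C$ be the subscheme of length two at $a_j$ given by a
tangent vector which projects to $d_j$. Take a complex line bundle so ample that its
sections vanishing on $\zeta$ generate the twisted ideal of $\zeta$. Let $\Lambda_j$
be the common zero locus of two such sections.

For a general pair of sections, $\Lambda_j$ is a curve which is smooth at $a_j$ and
contains $\zeta$. Passing through a given point other than $a_j$ is a condition of
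real codimension four on the pair. The set $\widetilde Y(\R)\cup\bigcup_iC_i(\C)$ is
a finite union of manifolds of real dimension at most three. Hence, for almost every
pair, $\Lambda_j$ meets this set only at $a_j$.

The curve $\Delta_j=\Lambda_j\cup\overline{\Lambda}_j$ is therefore defined over
$\R$ and has no real points. It misses $C_i$ for $i\ne j$. It meets $C_j$
transversally at $a_j$ and $\bar a_j$ only, with normal directions $d_j$ and
$\bar d_j$. Let $\widetilde X$ be a resolution of the blow-up of $\widetilde Y$
along $\bigcup\Delta_j$. Then $\widetilde X(\R)=Y(\R)$. Denote the strict transform
of $C_j$ by $\widehat C_j$.

{\it Step 3: the labels.}
We drop the index $j$ in this step. The normal bundle of $C$ is
$\OO_C\otimes T_vV$. The normal bundle of $\widehat C$ is the subsheaf of those
sections whose values at $a$ and $\bar a$ are multiples of $d$ and $\bar d$,
respectively. Over $\C$ it is thus
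\[
\OO(-\bar a)\,d\ \oplus\ \OO(-a)\,\bar d\ \cong\ \OO(-1)^{\oplus2}.
\]
Take a real affine coordinate $t$ on $C$ with $t(a)=\sqrt{-1}$. The rational section
\[
(t+\sqrt{-1})\,d+(t-\sqrt{-1})\,\bar d=2t\operatorname{Re}d-2\operatorname{Im}d
\]
spans a real subbundle $\OO(-1)$. As $t$ runs over $\R$, this line makes one half
turn with respect to the natural framing. So the flop of $\widehat C$ has the label
$\pm\mu+2\lambda$. Replacing $d$ by $\bar d$ reverses the half turn. We may
therefore choose each $d_j$ in Step 2 so that the sign is $\epsilon_j$.

{\it Step 4: each flop exists over a Zariski open set.}
The morphism $\pi_j$ is proper. Hence we can shrink $V_j$ around $v_j$ so that
$\CC_j$ misses $C_i$ and $\Delta_i$ for $i\neq j$, and $\Delta_j\cap\CC_j$ is smooth.
Consider the closed set of points of $V_j$ whose fibre meets $\Delta_j$ in a scheme
of length at least two. The point $v_j$ is isolated in this set, because $d_j$ and
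$\bar d_j$ are independent. We remove the rest of the set from $V_j$.

The preimage $U_j\subset\widetilde X$ of $\CC_j$ is now the blow-up of $\CC_j$ along
a smooth curve, and it is projective over $V_j$. The components of the geometric
fibres of $U_j\to V_j$ have the following anticanonical degrees:
\begin{itemize}
\item degree $2$ for a fibre of $\pi_j$ which misses $\Delta_j$;
\item degree $1$ for an exceptional line, and for the strict transform of a fibre
which meets $\Delta_j$ once;
\item degree $0$ for $\widehat C_j$.
\end{itemize}
Thus $-K_{U_j}$ is nef and big over $V_j$. By the relative base point free theorem
\cite[Theorem 3.24]{KM}, it defines a projective birational morphism
$c_j:U_j\to W_j$ onto a normal variety which contracts exactly $\widehat C_j$. The
flop of this contraction exists and is projective over $W_j$
\cite[Theorem 6.14]{KM}. Explicitly, if $E$ is the exceptional divisor over
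$\Delta_j$, then $E\cdot\widehat C_j=2$ and
\[
U_j^+=\operatorname{Proj}_{W_j}\bigoplus_{m\ge0}c_{j*}\OO(-mE).
\]
So $U_j^+$ is a variety over $\R$. By uniqueness of flops, it is the smooth flop
described in Section \ref{sect2.3}.

{\it Step 5: gluing.}
Let $U_0=\widetilde X\setminus\bigcup\widehat C_j$. Glue each $W_j$ to $U_0$ along
$U_j\setminus\widehat C_j$, and call the resulting scheme $W$. Glue the $U_j^+$ to
$U_0$ in the same way, and call the resulting scheme $X$. The morphisms
$\widetilde X\to W$ and $X\to W$ are proper and surjective, since this is true over
each chart of $W$.

The diagonal of $W$ is the image of the diagonal of $\widetilde X$ under the closed
map $\widetilde X\times\widetilde X\to W\times W$. Hence $W$ is separated. It is
complete because it is the image of $\widetilde X$. Therefore $X$ is a smooth
complete variety birational to $Y$. By Step 3 and Section \ref{sect2.3}, its real
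locus is $Y(\R)(L)$.
\end{proof}

It remains to find enough families of circles.

\section{Basic knots}
\label{sect4}

Let $Q\subset\PP^4$ be the quadric $z_1\bar z_1+z_2\bar z_2=x_0^2$, so that
$Q(\R)=S^3$. Here $z_i$ and $\bar z_i$ are conjugate linear forms in the real
coordinates, and they are independent over $\C$. From now on, $Y$ is the blow-up of
$Q$ at distinct real points $p_1,\dots,p_k$, where $k\geq 0$, and
\[
N=Y(\R)\cong S^3\#\underbrace{\R P^3\#\cdots\#\R P^3}_{k}.
\]
Let $\Pi_i\subset N$ be the exceptional plane over $p_i$, and put
$\Pi=\bigcup\Pi_i$. Each $\Pi_i$ is a one-sided $\R P^2$.

Projection from $p_i$ identifies the blow-up of $Q$ at $p_i$ with the blow-up of
$\PP^3$ along a conic without real points. The conic lies in a plane $H$, which is
the image of the exceptional divisor over $p_i$. This gives a birational
diffeomorphism
\begin{equation}
\label{projection}
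Y\dashrightarrow \operatorname{Bl}_{\{q_j\,:\,j\ne i\}}\PP^3,
\end{equation}
where $q_j\notin H$ is the image of $p_j$. It takes $\Pi_i$ to $H(\R)$.

For each subset $J\subset\{1,\dots,k\}$ we now construct a {\it basic knot} $F_J$.

\subsection{Round circles}

Let $V=\{z_1\bar z_1\ne1\}\subset\mathbb{A}^2$, and let $\CC\subset V\times\PP^2$ be
the conic bundle $z_2\bar z_2=(1-z_1\bar z_1)y^2$. Define
\[
\Phi=(x_0:z_1:\bar z_1:z_2:\bar z_2)=(y:yz_1:y\bar z_1:z_2:\bar z_2).
\]
This is an open immersion into $Q$ on $\{y\neq0\}$. It maps $\{y=0\}$ to the two
non-real points $(0:0:0:1:0)$ and $(0:0:0:0:1)$. So $(*)$ holds on $Q$, and also on
$Y$. Let $F_\emptyset$ be a member $\{z_1=\text{const}\}$ which misses the points
$p_i$. It is an unknot in $N\setminus\Pi$, and its natural framing is the one given
by a spanning disc.

\subsection{Knots through the exceptional planes}

Let $J\ne\emptyset$. Fix $i\in J$ and use \eqref{projection}. Choose a real line
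$A\subset H$ such that the points $q_j$, $j\in J\setminus\{i\}$, lie in distinct
planes through $A$. Take coordinates $(z_1:\bar z_1:z_2:\bar z_2)$ on $\PP^3$ with
$A=\{z_1=\bar z_1=0\}$. The functions $\theta=z_1/\bar z_1$ and $u=z_2/z_1$ identify
$\R P^3\setminus A$ with $S^1\times\C$, and $H$ is a level of $\theta$.

Write $q_j=(\theta_j,u_j)$ for $j\in J\setminus\{i\}$. Put
$h(\theta)=\prod(\theta-\theta_j)$, and choose a complex polynomial $f$ with
$f(\theta_j)=u_j$. We use the curves
\begin{equation}
\label{curves}
u=f(\theta)+h(\theta)w,\qquad w\in\C.
\end{equation}
More precisely, let $\CC=\PP^1\times\mathbb{A}^2\to\mathbb{A}^2$, with the real
structure whose real locus is $\{|\theta|=1\}\times\C$. Define
\[
\Phi(\theta,w,\bar w)=\bigl(\theta:1:\theta(f(\theta)+h(\theta)w):
\bar f(\theta^{-1})+\bar h(\theta^{-1})\bar w\bigr).
\]
This is an open immersion into $\PP^3$ where $\theta\ne0,\infty,\theta_j$. Since $h$
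has a simple zero at $\theta_j$, the map $\Phi$ lifts to a local isomorphism with
the blow-up of $q_j$ along $\{\theta=\theta_j\}$. The centre of $\{\theta=0\}$ lies
in the line $z_1=z_2=0$, and the centre of $\{\theta=\infty\}$ lies in the conjugate
line. These lines have no real points. Hence $(*)$ holds, and Lemma
\ref{invariance} gives a family of circles on $Y$.

Let $F_J$ be a member \eqref{curves} which misses $q_j$ for all $j\notin J$. It
crosses $H$ once. We have proved the following.

\begin{lemma}
\label{basic}
Each $F_J$ is a member of a family of circles on $Y$. It meets $\Pi_j$ transversally
in one point if $j\in J$, and it misses $\Pi_j$ if $j\notin J$.
\end{lemma}

\section{Band moves on labelled links}
\label{sect5}

Let $K\subset N$ be a knot, and let $\delta$ be an embedded arc which meets $K$
exactly in its end points. Thicken $\delta$ to a band $\delta\times[0,1]$ meeting
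$K$ in $\partial\delta\times[0,1]$, and replace these two arcs of $K$ by
$\delta\times\{0,1\}$. If the result $K'$ is connected, we say that it is obtained
from $K$ by a {\it band move} along $\delta$. Connectedness can always be arranged
by adding a half twist to the band. The two circles in $K\cup\delta$ which contain
$\delta$ are the {\it lobes} of the move. Thus $K$ and $K'$ are both band sums of
the lobes, and the move reverses the direction in which one lobe is traversed.

A band move changes the result of surgery. The next lemma compensates for the change
by inserting two parallel curves.

\begin{lemma}
\label{cut}
Let $K'$ be obtained from $K$ by a band move, and let $\alpha$ be either lobe. Let
$\Omega$ be a neighbourhood of the union of $K$ and the band. For every label on $K$
there is a labelled link $K'\cup\alpha_+\cup\alpha_-$ in $\Omega$, with $\alpha_\pm$
isotopic to $\alpha$, and a diffeomorphism
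\[
N(K)\cong N(K'\cup\alpha_+\cup\alpha_-)
\]
which is the identity outside $\Omega$.
\end{lemma}

\begin{proof}
Regard the band as a square $D$. Since both $K$ and $K'$ are connected, each of the
two arcs of $K$ outside $D$ joins opposite corners of $D$. Thicken these arcs to
strips, twisted so that their union $S$ with $D$ is orientable. Then $S$ is a torus
with one hole. Closing up the two arcs by the diagonals of $D$ gives curves
$\alpha,\beta\subset S$ which are isotopic to the lobes and meet once. The knots $K$
and $K'$ are the two smoothings of $\alpha\cup\beta$. So, up to isotopy in $S$, they
are $T^{\pm1}(\beta)$, where $T$ is the Dehn twist along $\alpha$. Hence
$K=T^{2e}(K')$ for some $e=\pm1$.

Take a product neighbourhood $S\times[-1,1]\subset\Omega$, and put
$\alpha_\pm=\alpha\times\{\pm\frac12\}$. Let $\lambda$ be the framing given by $S$.
Surgery on a curve $\alpha\times\{t\}$ along $\pm\mu+2\lambda$ amounts to cutting
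along $S\times\{t\}$ and regluing by $T^{2}$ or $T^{-2}$ (see \cite{Li}). Give
$\alpha_+$ and $\alpha_-$ opposite labels of this kind. For one of the two choices
of signs, there is a diffeomorphism $N(\alpha_+\cup\alpha_-)\to N$ which is
$T^{2e}\times\mathrm{id}$ on $S\times[-\frac12,\frac12]$ and the identity elsewhere.
After an isotopy in $\Omega$, it takes $K'$ to $K$. It takes meridian to meridian,
so the label of $K$ pulls back to a label of $K'$.
\end{proof}

\begin{definition}
A knot $K\subset N$ is {\it reducible} if the following holds. For every label on
$K$ and every link $L$ disjoint from $K$, there is a labelled link
$L'\subset N\setminus L$ such that
\begin{enumerate}
\item each component of $L'$ is isotopic in $N$ to a basic knot;
\item there is a diffeomorphism $N(K)\cong N(L')$ which is the identity near $L$.
\end{enumerate}
\end{definition}

Reducibility depends only on the isotopy class of $K$ in $N$, and basic knots are
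reducible. Reducible components of a labelled link can be replaced one at a time, by
including all the other components in $L$ at each stage.

\begin{corollary}
\label{step}
Let $K'$ be obtained from $K$ by a band move. If $K'$ and one of the lobes are
reducible, then $K$ is reducible.
\end{corollary}

\begin{proof}
Given $L$, use an isotopy preserving $K$ to move $\delta$ off $L$, and make the band
thin. Apply Lemma \ref{cut} with $\Omega$ disjoint from a neighbourhood of $L$. Then
replace $K'$, $\alpha_+$ and $\alpha_-$ in turn.
\end{proof}

\section{Some approximation lemmas}
\label{sect6}

The knots produced by Corollary \ref{step} are only isotopic to basic knots, and
they may be linked in any way. In this section we replace them by members of
families of circles. Let $G$ be the closure, in the $C^\infty$ topology on
$\mathrm{Diff}(N)$, of the group of birational diffeomorphisms of $Y$. It is a
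subgroup.

\begin{lemma}
\label{transitive}
If $K$ and $K'$ are isotopic knots in $N$, then $K'=g(K)$ for some $g\in G$.
\end{lemma}

\begin{proof}
We first construct elements of $G$. Let $b:N\to P$ be the blow-down to $P=S^3$, or
one of the blow-downs to $P=\R P^3$ given by \eqref{projection}. Let $\Sigma\subset P$
be its finite centre. An orthogonal complex structure $I$ on $\R^4$ defines a Hopf
action $x\mapsto e^{\varphi I}x$ on $P$, whose quotient map $q:P\to S^2$ is regular.
Every great circle of $S^3$, and every line of $\R P^3$, is an orbit of such an
action. For a smooth function $f$ on $S^2$ which vanishes on $q(\Sigma)$, put
\[
\tau_f(x)=e^{2\arctan f(q(x))\,I}x=\frac{(1-f^2)+2fI}{1+f^2}\,x,
\qquad f=f(q(x)).
\]
This map fixes the points of $\Sigma$, and its inverse is $\tau_{-f}$. It lifts to
$N$, and the lift depends continuously on $f$. If $f$ is a polynomial, the lift is a
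birational diffeomorphism. By Weierstrass approximation with interpolation on
$q(\Sigma)$, the lift of every $\tau_f$ belongs to $G$.

Now fix $y\in K$. Choose $b$ so that it is a local diffeomorphism at $y$, and put
$x=b(y)$. If $P=S^3$, compose $b$ with a M\"obius transformation so that
$-x\notin b(K)\cup\Sigma$. Among the great circles or lines through $x$, those which
meet $\Sigma$ or $b(K)\setminus\{x\}$ form a set of measure zero. So we can choose
two others whose tangents, together with that of $b(K)$, span $T_xP$. Let $I_1,I_2$
define Hopf actions with these orbits, and let $q_1,q_2$ be the quotient maps.

By compactness, there are an arc $B\subset b(K)$ around $x$ and discs $D_i$ around
$q_i(x)$ with the following properties: $q_i$ embeds $B$, and $q_i^{-1}(D_i)$ misses
$\Sigma$ and meets $b(K)$ only in the interior of $B$. These properties persist for
knots which are $C^1$-close to $K$.

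Let $K_1$ and $K_2$ be $C^1$-close to $K$, and suppose that they differ only in a
sufficiently small neighbourhood of $y$, which depends only on the choices above.
Parametrize $b(K_1)$ near $x$ by $c(s)$. The map
\[
(s,\varphi_1,\varphi_2)\mapsto e^{\varphi_2I_2}e^{\varphi_1I_1}c(s)
\]
gives local coordinates near $x$. In these coordinates $b(K_2)$ is the graph of
$C^1$-small functions $\varphi_1(s),\varphi_2(s)$ with small support. Choose $f_1$
supported in $D_1$ such that $2\arctan f_1(q_1(c(s)))=\varphi_1(s)$. Then
$\tau_{f_1}$ moves this arc to $e^{\varphi_1(s)I_1}c(s)$ and fixes the rest of
$b(K_1)$. In the same way, a twist for $I_2$ supported over $D_2$ moves the new knot
to $b(K_2)$. Hence $K_2\in G\cdot K_1$.

Cover $K$ by finitely many such neighbourhoods. A knot close to $K$ is given by a
small normal vector field along $K$. Using a partition of unity, we reach it from
$K$ by finitely many of the above steps. Thus every $G$-orbit is open in the space
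of knots. Every orbit is then also closed, so it is a union of isotopy classes.
\end{proof}

\begin{lemma}
\label{members}
Let $L\subset N$ be a labelled link whose components are isotopic to basic knots.
Then $N(L)\cong N(L')$ for a labelled link $L'$ which satisfies the assumptions of
Proposition \ref{key}.
\end{lemma}

\begin{proof}
Let $K$ be a component of $L$. By Lemma \ref{transitive}, $K=g(F_J)$ for some $J$
and some $g\in G$. Let $\lambda$ be the image under $g$ of the natural framing, and
write the label of $K$ as $n\mu+2\lambda$. Add a small meridian circle of $K$, with
surgery coefficient $\pm\frac12$ relative to its spanning disc. By the Rolfsen twist
\cite[Section 9.H]{Ro}, the result of surgery stays the same if we also change $n$
by $\pm4$. Since $n$ is odd, finitely many such circles bring us to $n=\pm1$.

Each added circle is of the form $g'(F_\emptyset)$ with $g'\in G$. The map $g'$
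carries the natural framing of $F_\emptyset$ to the framing given by a spanning
disc. Thus every component of the enlarged link is the image of a basic knot under
an element of $G$, and its label is $\pm\mu+2\lambda$ for the transported natural
framing. Approximate these elements of $G$, separately for each component, by
birational diffeomorphisms. This changes the framed link by a small isotopy. By
Lemmas \ref{invariance} and \ref{basic}, the new components are members of families
of circles.
\end{proof}

\section{Proof of main theorem}
\label{sect7}

We prove Theorem \ref{main1} in the following more precise form.

\begin{theorem}
\label{main2}
Let $M$ be a closed connected orientable $3$-manifold, and put
$k=\dim H_1(M;\Z/2)$. There are a smooth projective rational threefold
$\widetilde X$ with $\widetilde X(\R)\cong S^3\#\,k\R P^3$, and finitely many
disjoint real rational curves in $\widetilde X$ with normal bundle
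$\OO(-1)^{\oplus2}$, such that:
\begin{enumerate}
\item the simultaneous flop $X$ of these curves is a smooth complete variety;
\item $X(\R)$ is diffeomorphic to $M$.
\end{enumerate}
\end{theorem}

We first show that every knot in $N$ is reducible, beginning with the knots which
miss the exceptional planes.

\begin{lemma}
\label{claim1}
Every knot $K\subset N\setminus\Pi$ is reducible.
\end{lemma}

\begin{proof}
Regard $K$ as a knot in $S^3$. Arcs and isotopies can be chosen to avoid the points
$p_i$. We use induction on the number of crossings in a diagram of $K$. If there are
none, then $K$ is isotopic to $F_\emptyset$.

Otherwise, choose a crossing, and let $\delta$ be the vertical arc between its two
strands. One of the two smoothings of the crossing is a knot $K'$, and it is
obtained from $K$ by a band move along $\delta$. The lobes are the two components of
the other smoothing. These three knots have diagrams with fewer crossings, so
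Corollary \ref{step} applies.
\end{proof}

\begin{lemma}
\label{claim2}
Every knot $K\subset N$ is reducible.
\end{lemma}

\begin{proof}
Orient $K$ and make it transverse to $\Pi$. We use induction on $n=|K\cap\Pi|$. By
Lemma \ref{claim1}, we may assume $n\ge1$.

Consider a band move whose band misses $\Pi$. The $n$ intersection points are shared
between its two lobes. So one lobe has fewer than $n$ of them, and this lobe is
reducible. By Corollary \ref{step}, it is enough to transform $K$ into a reducible
knot by isotopies and such band moves, without increasing $n$.

{\it Case 1: $K$ meets some $\Pi_i$ in two points $x$ and $y$.}
Since $\Pi_i$ is one-sided, there is an embedded path $\gamma\subset\Pi_i$ from $x$
to $y$ along which the two co-orientations given by $K$ agree. We choose it to avoid
the other points of $K$. Take a thin strip $\gamma\times[-1,1]$ transverse to
$\Pi_i$ which meets $K$ in $\{x,y\}\times[-1,1]$. Both of these arcs are oriented
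upwards. Therefore the band $\gamma\times[-1,-\frac12]$ produces a connected curve
$K'$. This curve contains the arc
\[
\bigl(\{x,y\}\times[-\tfrac12,1]\bigr)\cup\bigl(\gamma\times\{-\tfrac12\}\bigr),
\]
which can be pushed across the strip to $\gamma\times\{1\}$. So $K'$ is isotopic to
a knot with $n-2$ intersection points, and it is reducible.

{\it Case 2: $K$ meets each $\Pi_i$ at most once.}
Let $J$ be the set of indices of the planes which it meets. If $n\geq 3$, choose an
arc $\delta\subset N\setminus\Pi$ whose end points cut off a subarc of $K$
containing exactly two consecutive intersection points. A band move along $\delta$
reverses this subarc, and so it exchanges the order of the two points. After
finitely many such moves, $K$ meets the planes in the same cyclic order as $F_J$.
For $n\le2$ this is already the case.

The images of $K$ and $F_J$ in $S^3$ pass smoothly through the points $p_i$,
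$i\in J$. After an isotopy of $S^3$ which fixes all the $p_i$, they agree near these
points as oriented curves. Such an isotopy lifts to $N$. Outside small balls around
$p_1,\dots,p_k$, the two knots now consist of arcs with the same end points. The
complement of the balls is simply connected, so corresponding arcs are homotopic
relative to their ends. A generic homotopy transforms $K$ into $F_J$ by isotopies
and finitely many crossing changes in balls disjoint from $\Pi$. Finally, a crossing
change is a composite of two band moves in its ball: pass to the connected
smoothing, and from there to the opposite crossing. Since $F_J$ is reducible, so is
$K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $Y$ and $N$ be as in Section \ref{sect4}, with $k$ points blown up. Then $Y$ is
rational and $\dim H_1(N;\Z/2)=k$. By Theorem \ref{BM}, we have $M\cong N(L)$ for a
labelled link $L$. By Lemma \ref{claim2}, we can replace its components one at a
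time, so that each component becomes isotopic to a basic knot. By Lemma
\ref{members}, we can further assume that $L$ satisfies the assumptions of
Proposition \ref{key}. The varieties $\widetilde X$ and $X$ constructed in the proof
of that proposition have the required properties.
\end{proof}

\begin{remark}
\label{nonor}
The argument uses orientability in two places: in Theorem \ref{BM}, and in Lemma
\ref{cut}, where the lobes must have orientable neighbourhoods. We do not know
whether Theorem \ref{main1} holds for every non-orientable $3$-manifold. For these
manifolds, Theorem \ref{moish} still gives a Moishezon model.
\end{remark}

A closed hyperbolic $3$-manifold is prime, and it is of none of the types named in
Theorem \ref{proj} unless it is one of the finitely many exceptions. Comparing that
theorem with ours gives the following.

\begin{corollary}
Every closed connected orientable hyperbolic $3$-manifold is the real locus of a
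smooth complete rational variety. With at most finitely many exceptions, no such
variety is projective.
\end{corollary}

\end{document}
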